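\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\nopagebreak\hfill\rule{2mm}{2.5mm}\par\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\AAA}{\mathcal A}
\newcommand{\OOO}{\mathcal O}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{Alternating groups and Hubbard trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to signs, the action of the absolute Galois group on
almost all quadratic Hubbard trees. Consider the polynomials $z^2+c$
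whose critical value has preperiod $k$ and eventual period $n$. Outside
an explicit set of pairs $(k,n)$ of density zero, the Galois group of
these parameters is the full alternating or symmetric group. Even
permutations can be prescribed independently for different pairs.
\end{abstract}

\tableofcontents

\section{Introduction}

The absolute Galois group $\Gamma=\mathrm{Gal}(\Qbar/\Q)$ permutes the
postcritically finite polynomials, and hence the {\em Hubbard trees}
which classify them. Pilgrim \cite{Pil} proved that this action is
faithful, and asked to what extent its orbits are separated by the
monodromy groups of iterates. Behind that question lies a more basic
one: which permutations of Hubbard trees come from $\Gamma$?

This is already difficult in degree two. The preperiod $k$ and eventual
period $n$ of the critical value of $z^2+c$ are Galois invariants, and
Milnor \cite{Mil} suggested that there are no others. Goksel \cite{Gok}
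and Buff, Epstein and Koch \cite{BEK} confirmed this for $n\le3$; see
\cite{BG} for further discussion. Recent work restricts the
postcritically finite maps defined over CM fields \cite{San} and over
cyclotomic or abelian extensions \cite{IM,Zha}. To my knowledge, the
Galois group itself has not been found for any infinite family of pairs
$(k,n)$.

The main result of this paper (Theorem \ref{thm:main}) is that
$\Gamma$ acts on the parameters of type $(k,n)$ as the {\em full
alternating or symmetric group}, provided that $n$ does not divide $k$,
that $2^k\ge400(k+n)$, and that $k/\gcd(k,n)$ exceeds an absolute
constant. These conditions hold for all but a proportion
$O(L^{-1+\epsilon})$ of the quadratic Hubbard trees with $L$
postcritical points. Moreover, the actions for different types are
independent up to signs (Theorem \ref{thm:trees}). For these trees,
then, there are no further Galois invariants of single trees, nor of
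pairs, triples, or any other tuples omitting at least two trees of each
type.

Three ingredients enter the proof. First, reduction modulo $2$ divides
the parameters into {\em clusters} of size $2^k$, and we compute the
inertia group exactly: it acts on each cluster as the affine group of
$\F_{2^k}$. Second, the clusters at different places above $2$ cannot fit
together. If they did, too small a set of points on the dynatomic curve
would fail to impose independent conditions on functions of low degree.
Finally, a Galois-invariant relation between parameters which is
compatible with inertia forces congruences between their critical orbits.
Such congruences produce a periodic curve for a product of two distinct
quadratic polynomials, and no such curve exists. Together these facts
show that the Galois group is doubly transitive, and we finish with the
classification of doubly transitive groups.

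The factorization modulo $2$ with which we begin is the one used in
\cite{Gok,BEK}. The comparison of a congruence with an archimedean bound
goes back to Dobrowolski \cite{Dob}; see \cite{HS} for a dynamical
version. In \S5 we use the determinant method of Bombieri and Pila
\cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}. Our
argument does not decide between the alternating and symmetric groups,
and it does not apply when $n$ divides $k$. In particular it says nothing
about periodic critical points.

\head{Organization of this paper.} In \S2 we fix notation and state the
main theorem. In \S3 we compute the action of inertia. In \S4 we show
that no proper set of parameters is a union of clusters at every place
(Theorem \ref{thm:clusters}). In \S5 we rule out congruences between
critical orbits, and in \S6 we prove the main theorem. \S7 restates the
result for Hubbard trees and treats all types at once.

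\section{Misiurewicz parameters}

Let $f_c(z)=z^2+c$ and $a_j(c)=f_c^{\circ j}(0)$. For $j\ge1$ the
polynomial $a_j\in\Z[c]$ is monic of degree $2^{j-1}$. We say that $c$
has {\em type} $(k,n)$ if the critical value $a_1(c)=c$ has exact
preperiod $k$ and eventual period $n$. The postcritical set then consists
of the $k+n$ distinct points $a_1(c),\dots,a_{k+n}(c)$. When $k\ge1$ one
calls $c$ a {\em Misiurewicz parameter}. (Many authors record the
preperiod $k+1$ of the critical point instead.)

\head{Notation.}
\begin{itemize}
\item $\Omega=\Omega_{k,n}$, the set of parameters of type $(k,n)$, and
$N=|\Omega|$;
\item $G=G_{k,n}$, the image of $\Gamma$ in the symmetric group of
$\Omega$;
\item $q=2^k$, \ $g=\gcd(k,n)$, \ $L=k+n$;
\item $r=\sum_{d|n}\mu(n/d)2^{d-1}$, half the degree of the $n$th
dynatomic polynomial;
\item $F=a_{k+n}+a_k\in\Z[c]$.
\end{itemize}

\begin{thm}\label{thm:main}
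There is an absolute constant $C$ with the following property. Suppose
that
\[ n\nmid k,\qquad 2^k\ge400(k+n),\qquad k\ge C\gcd(k,n). \]
Then $G_{k,n}$ is the alternating or the symmetric group on the $2^kr$
parameters of type $(k,n)$. The third condition is not needed when
$\gcd(k,n)=1$ and $n\ge3$.
\end{thm}

For example, the Galois group of the $24576$ parameters of type $(13,3)$
contains $A_{24576}$.

\head{Convention.} {\em Until \S7 we assume that $n\nmid k$ and
$q\ge400L$.} Thus $n\ge2$ and $k\ge13$.

\medskip

If $c\in\Omega$, then the periodic preimage of $a_{k+1}(c)$ is $-a_k(c)$.
Conversely, suppose that $-a_k(c)$ has exact period $n$. Then
$a_k(c)\ne0$ because $n\nmid k$, so $a_k(c)$ is not periodic. Hence
\[ \Omega=\{c \;|\; -a_k(c)\mbox{ has exact period $n$ under }f_c\}. \]
In particular $\Omega$ consists of roots of the monic polynomial $F$, and
$N\le2^{L-1}$.

\head{Small polynomials.} For $c\in\Omega$ the critical orbit is bounded,
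so $|a_j(c)|\le2$ for all $j$. If $l=\sum_{b\in B}2^b$ is a binary
expansion, put
\[ e_l(c,x)=\prod_{b\in B}f_c^{\circ b}(x),\qquad e_l(c)=e_l(c,c). \]
These are monic of degree $l$ in $x$ and in $c$ respectively, and
\begin{equation}\label{eq:small}
|e_l(c,a_i(c))|\le2^j\qquad(c\in\Omega,\ l<2^j).
\end{equation}

By a {\em place} we mean an embedding of $\Qbar$ in $\Qbar_2$. It
determines a valuation $v$ with $v(2)=1$. We shall use twice the fact
that an algebraic integer vanishes if it has valuation at least $t$ at
every place and all its complex conjugates have modulus less than $2^t$.

\section{Inertia}

Fix a place. Let $\OOO$ be the valuation ring of $\Qbar_2$ and $\F$ its
residue field. Let $W$ be the ring of integers of the maximal unramified
extension of $\Q_2$, and let $I$ be the inertia group.

\head{Reduction modulo 2.} We have $a_j\equiv A_j \pmod 2$, where
\[ A_j(c)=c+c^2+c^4+\dots+c^{2^{j-1}} \]
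is additive and separable. Put $b_j=a_{j+n}-a_j$. Then $b_1=a_n^2$ and
$b_{j+1}=b_j(b_j+2a_j)$. So $b_k$ is divisible by $a_n^2$, we have
$b_j\equiv a_n^{2^j}\pmod 2$, and
\begin{equation}\label{eq:mod4}
F=b_k+2a_k\equiv a_n^q+2a_{k-1}a_n^{q/2}+2a_k\pmod4.
\end{equation}
Thus every root of $F$ reduces to a root of $A_n$. The roots of $A_n$ are
the elements of trace zero in $\F_{2^n}$.

Let $X$ be the set of $x\in\F$ for which $0$ has exact period $n$ under
$z^2+x$. By M\"obius inversion $|X|=r$. We have
$2^{n-2}\le r<2^{n-1}$, and the first inequality is strict for $n\ge3$.
It follows that $X$ spans $\ker A_n$ over $\F_2$.

The polynomial $f_c^{\circ n}(z)-z$ is separable modulo the maximal ideal
of $\OOO$, so reduction preserves the exact periods of its roots. If $c$
is a root of $F$ with residue $x$, then $-a_k(c)$ reduces into the cycle
of $0$ under $z^2+x$. Hence $c\in\Omega$ if and only if $x\in X$.

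\begin{defn}
For $x\in X$, the {\rm cluster} $\Omega_x$ is the set of $c\in\Omega$
with residue $x$. For $c\in\Omega_x$ we put $s(c)=c-c_x$, where $c_x\in W$
is the root of $a_n$ lifting $x$.
\end{defn}

Let $\aaa=\{v\ge1/q\}$, so that $\aaa^2=\{v\ge2/q\}$. Both $\aaa/\aaa^2$
and $\OOO/\aaa^2$ are vector spaces over $\F=W/2W$. The formula
\[ \wp(s)=(s^q+2s)/2 \]
defines an $\F_q$-linear, $I$-equivariant map
$\wp:\aaa/\aaa^2\to\OOO/\aaa^2$. Let $\varpi^{q-1}=-2$. The roots of
$s^q+2s$ are $0$ and the conjugates of $\varpi$, and any two differ by an
element of valuation $1/(q-1)$. If $s\in\aaa$ is congruent to none of them
modulo $\aaa^2$, then $v(s^q+2s)<1+2/q$. So $\ker\wp=\F_q\varpi$.

\begin{prop}\label{prop:cluster}
The elements of $\Omega_x$ are simple roots of $F$, and $s$ maps
$\Omega_x$ bijectively onto $\wp^{-1}(A_k(x))$. In particular
$|\Omega_x|=q$ and $N=rq$.
\end{prop}

\pf Since $a_n^2$ divides $b_k$, we can write
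\[ F(c_x+s)=A_n(s^q)+2\alpha+2\beta s+2s^2Q(s),\qquad Q\in W[s]. \]
Here $\alpha=a_k(c_x)$ has residue $A_k(x)$, which is nonzero because
$n\nmid k$, and $\beta=a_k'(c_x)\equiv1\pmod2$. By the Newton polygon
there are $q$ roots with $v(s)>0$, counted with multiplicity, and all have
$v(s)=1/q$. The equation shows that each satisfies $\wp(s)=A_k(x)$. So any
two differ by an element of valuation at least $1/(q-1)$. At each of them
$v(F')=1$, so all these differences have valuation exactly $1/(q-1)$.
Hence the $q$ roots are distinct modulo $\aaa^2$.
\qed

Let $U\subset\F$ be the $\F_q$-span of $A_k(X)$. To find its dimension,
write $A_k=B\circ A_g$ and $A_n=B'\circ A_g$, where
\[ B(y)=\sum_{j<k/g}y^{2^{gj}},\qquad B'(y)=\sum_{j<n/g}y^{2^{gj}}. \]
These maps are $\F_{2^g}$-linear. They are coprime as polynomials in the
Frobenius $y\mapsto y^{2^g}$, so $B$ restricts to a bijection of
$\ker B'$. By counting, $A_g(\ker A_n)=\ker B'$. This is a subspace of
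$\F_{2^n}$ of dimension $n/g-1$ over $\F_{2^g}$. Since $\F_q$ and
$\F_{2^n}$ are linearly disjoint over $\F_{2^g}$, we obtain
\[ \dim_{\F_q}U=n/g-1. \]

\begin{prop}\label{prop:inertia}
The image of $I$ in $G$ is the group $V\rtimes\F_q^\times$ of all
$\F_q$-linear automorphisms of $E=\wp^{-1}(U)$ which induce the identity
on $U$. Here $V=\mathrm{Hom}_{\F_q}(U,\F_q\varpi)$ is elementary abelian
of order $2^{k(n/g-1)}$. The orbits of $I$ on $\Omega$ are the clusters,
and some $\tau\in G$ has order $q-1$ and exactly $r$ fixed points.
\end{prop}

\pf Let $a\in W$ be a unit. The argument just given shows that the roots
of $s^q+2s-2a$ map bijectively onto the fiber of $\wp$ over the residue
of $a$. This polynomial is Eisenstein, so $I$ is transitive on every
fiber over $U-\{0\}$.

The group $I$ acts trivially on $U$, and acts on $\F_q\varpi$ through a
surjection $\chi:I\to\F_q^\times$. The image $V_0$ of $\ker\chi$ is a
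subgroup of $V$ normalized by $I$, hence an $\F_q$-subspace. Since
$\ker\chi$ is normal of index prime to $q$, it is still transitive on each
of the above fibers. So no nonzero element of $U$ is killed by all of
$V_0$, and $V_0=V$. Finally $s(\Omega)$ spans $E$, so the actions on $E$
and on $\Omega$ have the same kernel. For $\tau$ take a generator of a
complement to $V$.
\qed

\head{Linked parameters.} We call $c,c'\in\Omega$ {\em linked} at the
given place if $s(c')=\theta s(c)$ in $E$ for some
$\theta\in\F_q^\times$. If $x,x'$ are the residues of $c,c'$, this implies
$A_k(x')=\theta A_k(x)$. So $\theta\in\F_{2^g}$, and by the injectivity of
$B$ on $\ker B'$ we get $A_g(x')=\theta A_g(x)$. With Proposition
\ref{prop:inertia} this gives

\begin{cor}\label{cor:linked}
Let $c\in\Omega$. Each cluster contains at most one point linked to $c$,
and the stabilizer of $c$ in $I$ is transitive on its remaining points. At
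most
\[ \ell=(2^g-1)2^{g-1} \]
points of $\Omega$ are linked to $c$, including $c$ itself.
\end{cor}

A linear relation in $E$ is only a congruence of precision $2/q$. It
implies much stronger congruences along critical orbits.

\begin{lemma}\label{lemma:congruence}
Let $c_1,\dots,c_d\in\Omega$ and $\theta_1,\dots,\theta_d\in\F_{2^g}$
satisfy $\sum\theta_is(c_i)=0$ in $E$. Then the element
\[ \sum_i\theta_i^{2^j}a_j(c_i)\;\in\;\OOO/\sqrt2\,\OOO \]
depends only on the class of $j$ modulo $g$.
\end{lemma}

\pf For $c\in\Omega$ we have $a_n(c)\equiv s(c)$ modulo $\aaa^2$. By
(\ref{eq:mod4}),
\[ a_k(c)\equiv s(c)^q/2\pmod{\sqrt2}. \]
The right side is an $\F_q$-linear function of $s(c)\in\aaa/\aaa^2$. So
$\sum\theta_iA_k(c_i)=0$ in $\OOO/\sqrt2\,\OOO$. That is, $B(y)=0$, where
$y=\sum\theta_iA_g(c_i)$. The residue of $y$ in $\F$ lies in
$\ker B\cap\ker B'=0$. Thus $y$ is nilpotent, $B(y)$ is a unit multiple of
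$y$, and $y=0$. Since $A_{j+g}-A_j=A_g^{2^j}$ in characteristic two, the
sums for $j+g$ and for $j$ differ by $y^{2^j}=0$.
\qed

\section{Unions of clusters}

The partition of $\Omega$ into clusters depends on the place. In this
section we prove

\begin{thm}\label{thm:clusters}
A nonempty subset of $\Omega$ which is a union of clusters at every place
is equal to $\Omega$.
\end{thm}

We use the following result of Bousch \cite{Bou}; see also \cite{LS}.

\begin{thm}\label{thm:bousch}
The dynatomic polynomial $\Phi_n(c,z)$ of $z^2+c$ is irreducible over
$\C$.
\end{thm}

\head{Functions of periodic points.} Let
$\AAA=\Z[c,z]/(f_c^{\circ n}(z)-z)$ and $z_i=f_c^{\circ i}(z)$, with
indices modulo $n$. For $S\subset\{0,\dots,n-1\}$ put
$z_S=\prod_{i\in S}z_i$, and let $S'$ be the complement of $S$. The
monomials $c^iz_S$ form a basis of $\AAA$. Give $c^iz_S$ the {\em weight}
$i+|S|/2$, and let $\AAA_m$ be the span of the monomials of weight at most
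$m$. The relations $z_i^2=z_{i+1}-c$ show that
$\AAA_m\AAA_{m'}\subset\AAA_{m+m'}$. Note that $\AAA_m$ is also spanned by
the $e_i(c)z_S$ with $i+|S|/2\le m$.

The substitution $z=-a_k(c)$ identifies $\AAA/(z+a_k)$ with $\Z[c]/(F)$.
In this way we evaluate elements of $\AAA$ at roots of $F$, and we regard
$\Omega$ as a set of points on the curve $\Phi_n=0$.

Let $\Lambda=2^nz_0\cdots z_{n-1}-1$, the derivative of
$f_c^{\circ n}(z)-z$. It is a $2$-adic unit on $\Omega$, so it does not
vanish there. Now fix $c$, and let $z,z'$ be roots of
$f_c^{\circ n}(z)-z$. The divided difference of this polynomial at $z,z'$
is $\prod_i(z_i+z_i')-1$. It vanishes for $z\ne z'$ and equals $\Lambda$
for $z=z'$. Consequently, if $b$ is a function on some set of roots and
$\Tr$ denotes the sum over that set, we have Euler's formula
\begin{equation}\label{eq:euler}
\Lambda b=\sum_S\Tr(bz_{S'})\,z_S-\Tr(b).
\end{equation}

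\begin{lemma}\label{lemma:rr}
Let $m\ge n$ be an integer. The restrictions to $\Omega$ of elements of
$\AAA_m$ span a space of dimension at most $2rm+1$. If
$\Theta\subset\Omega$ and $|\Theta|\le2r(m-n)$, then every function on
$\Theta$ is the restriction of an element of $\AAA_m\otimes\C$.
\end{lemma}

\pf Let $Y$ be the smooth projective model of $\Phi_n=0$. It is connected
by Theorem \ref{thm:bousch}. The polar divisor $P$ of $c$ has degree $2r$,
and $z_i=O(|c|^{1/2})$ near $P$. So elements of $\AAA_m$ have poles bounded
by $mP$, which gives the first claim.

The function $\Lambda$ has at most $rn$ zeros on $Y$. At a finite point
where $c$ has local degree $e$, it vanishes to order at least $e-1$. By
Riemann--Hurwitz the genus $\gamma$ of $Y$ satisfies
$2\gamma-2\le rn-2r$. Put $m_0=m-\lceil n/2\rceil$. Then
$2rm_0-|\Theta|>2\gamma-2$. By Riemann--Roch, a function $b$ on $Y$ with
poles bounded by $m_0P$ can take arbitrary values on $\Theta$. Apply
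(\ref{eq:euler}) to the roots of $\Phi_n$. Each $\Tr(bz_{S'})$ is a
polynomial in $c$ of degree at most $m_0+|S'|/2$. So $\Lambda b$ is the
restriction of an element of $\AAA_m\otimes\C$, and $\Lambda$ has no zeros
on $\Theta$.
\qed

The next lemma says that a union of clusters is cut out, to high
precision, by a function of small weight.

\begin{lemma}\label{lemma:cut}
Fix a place, a union of clusters $\Theta$, and $h>0$. There is an
$\eta\in\AAA_h\otimes W$ such that $v(\eta-\Lambda1_\Theta)\ge h-n/2$ at
every root of $F$.
\end{lemma}

\pf Normalize the absolute value of $\Qbar_2$ by $|2|=1/2$. Let $|c|\le2$
and $f_c^{\circ n}(z)=z$. Then $|z_i|\le\sqrt2$, since larger points
escape. The differences $u_i=z_{i+1}-z_i$ satisfy
$u_{i+1}=u_i(u_i+2z_i)$, and $|2z_i|<1$. If $|u_0|>1$, the sequence
$|u_i|$ would increase strictly, contradicting periodicity. So
$|u_0|\le1$.

At a root of $F$ with residue $x$, the residue of $u_0$ is
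$A_{k+1}(x)+A_k(x)=x^q$. So there is an $\epsilon\in W[u_0]$ whose
reduction agrees with $1_\Theta$ on the roots of $F$. Replacing $\epsilon$
by $\epsilon^{2^j}$ with $j$ large, we may assume that
$v(\epsilon-1_\Theta)\ge h$ at these roots.

Apply (\ref{eq:euler}) to $b=\epsilon$ and the set of all roots of
$f_c^{\circ n}(z)-z$. On the disc $|c|\le2$ we have $|\epsilon|\le1$, so
the polynomial $\Tr(\epsilon z_{S'})$ is bounded there by $2^{|S'|/2}$.
Its coefficient of $c^i$ therefore has valuation at least $i-|S'|/2$. In
other words, a monomial of weight $w$ occurs in $\Lambda\epsilon$ with a
coefficient of valuation at least $w-n/2$. Let $\eta$ be the sum of the
terms of weight at most $h$. Since $c$ and the $z_i$ are integral at the
roots of $F$, the lemma follows.
\qed

\head{Linear relations.} By a {\em relation of weight $m$} we mean a
function $\omega$ on the roots of $F$ such that
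\[ \sum_{F(c)=0}\omega\varphi=0\qquad\mbox{for all }\varphi\in\AAA_m, \]
where roots are counted with multiplicity. We call it {\em small} if its
values are algebraic integers, and those on $\Omega$ have all their
conjugates bounded by $2^{18L}$.

\begin{lemma}\label{lemma:split}
Let $\omega$ be a small relation of integer weight $m$, where
$24L\le m\le q$. Let $\Theta$ be a union of clusters at every place, and
suppose that $\omega$ does not vanish identically on $\Theta$. Then
$|\Theta|>2r(m-24L)$.
\end{lemma}

\pf Put $h=23L$. Let $\varphi=e_i(c)z_S\in\AAA_{m-h}$, and consider the
algebraic integer
\[ \xi=\sum_\Theta\omega\Lambda\varphi. \]
At any place, take $\eta$ from Lemma \ref{lemma:cut}. Then
$\eta\varphi\in\AAA_m\otimes W$, so the sum of $\omega\eta\varphi$ over
the roots of $F$ is zero. Hence $v(\xi)\ge h-n/2>22L$.

On the other hand, on $\Omega$ we have $|\Lambda|\le2^{2L}$, and
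$|\varphi|\le2^L$ by (\ref{eq:small}). So every conjugate of $\xi$ has
modulus at most $2^{L+18L+2L+L}=2^{22L}$. Thus $\xi=0$. The nonzero
function $\omega\Lambda$ on $\Theta$ therefore annihilates $\AAA_{m-h}$,
and Lemma \ref{lemma:rr} gives $|\Theta|>2r(m-h-n)$.
\qed

\begin{lemma}\label{lemma:relations}
There is a small relation of weight $q/4-2$ which vanishes nowhere on
$\Omega$. There is a small relation of weight $3q/8$ which does not vanish
identically on $\Omega$.
\end{lemma}

\pf For the first we take $\omega=a_{k-1}$. It has no zeros on $\Omega$
and is bounded there by $2$. Introduce a variable $T$ of weight $q/2-1$,
and consider
\[ \AAA[T]\big/\big(a_{k-1}^2+T(c+z)\big). \]
This is a free $\Z[T]$-module on the $c^iz_S$ with $i<q/2$, and reduction
to this basis does not increase weight. If $\varphi\in\AAA_{q/4-2}$, then
$a_{k-1}\varphi$ has weight less than that of $T$. So the diagonal entries
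of multiplication by $a_{k-1}\varphi$ do not involve $T$. At $T=0$ the
trace is zero, since $a_{k-1}$ is then nilpotent. At $T=1$ the ring is
$\Z[c]/(F)$, and the trace is the required sum.

For the second, we seek $\omega=\sum_{l<N}w_le_l(c)$ on $\Omega$, with
$w_l\in\Z$, and set $\omega=0$ at the other roots of $F$. By Lemma
\ref{lemma:rr}, it suffices to impose $\sum_\Omega\omega\varphi=0$ for at
most $3N/4+1\le4N/5$ elements $\varphi=e_i(c)z_S$. These are linear
equations in the $N$ unknowns $w_l$, with integer coefficients bounded by
$2^{3L}$. Siegel's lemma gives a nonzero solution with
$|w_l|\le(N2^{3L})^4\le2^{16L}$. Then $|\omega|\le2^{18L}$ on $\Omega$.
Being a nonzero polynomial of degree less than $N$, $\omega$ does not
vanish identically there.
\qed

\noindent{\bf Proof of Theorem \ref{thm:clusters}.} Otherwise $\Omega$
splits into two nonempty parts, each a union of clusters at every place.
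By Lemmas \ref{lemma:split} and \ref{lemma:relations}, both parts have
more than $2r(q/4-25L)$ elements, and one has more than $2r(3q/8-24L)$.
Thus $rq>5rq/4-98rL$, contrary to $q\ge400L$.
\qed

\section{Congruences between critical orbits}

For distinct $c_1,\dots,c_d\in\Omega$, put
\[ \Psi=f_{c_1}\times\dots\times f_{c_d},\qquad
   p_j=(a_j(c_1),\dots,a_j(c_d))\in\C^d. \]
Then $\Psi(p_j)=p_{j+1}$, and any two of $p_1,\dots,p_k$ differ in every
coordinate. The following theorem is due to Medvedev and Scanlon
\cite[Prop.~2.21]{MS}, who reduce it to the case $d=2$, and to Ghioca,
Nguyen and Ye \cite[Thm.~1.4]{GNY}, who treat that case.

\begin{thm}\label{thm:periodic}
Let $c_1,\dots,c_d\in\C-\{0,-2\}$ be distinct. On any proper irreducible
subvariety of $\C^d$ which is periodic under
$f_{c_1}\times\dots\times f_{c_d}$, some coordinate is constant.
\end{thm}

\begin{lemma}\label{lemma:det}
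For each $d$ there is a constant $D$ with the following property. Suppose
that, at each place, a given set of the points $p_j$ satisfies a common
congruence
\[ \theta_1x_1+\dots+\theta_dx_d\equiv\beta\pmod{\sqrt2}, \]
where $\theta_i\in\OOO^\times$ and $\beta\in\OOO$ may depend on the place.
Then this set lies on a hypersurface of degree less than $D$.
\end{lemma}

\pf Let $D$ be a power of $2$. The polynomials in $d$ variables of degree
less than $D$, with algebraic integer coefficients, have a basis
consisting of the products $\prod_ie_{l_i}(c_i,x_i)$ with $\sum l_i<D$.
Let $M\le D^d$ be their number. If our set lies on no such hypersurface,
then it contains $M$ points at which the determinant $\Delta$ of the
values of this basis is nonzero. By (\ref{eq:small}), every conjugate of
$\Delta$ has modulus at most $M!\,D^{dM}\le D^{2dM}$.

At a given place, another basis over $\OOO$ is formed by the polynomials
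\[ x_1^{l_1}\cdots x_{d-1}^{l_{d-1}}
   \Big(\sum\theta_ix_i-\beta\Big)^{l_d},\qquad\sum l_i<D. \]
The mean value of $l_d$ is $(D-1)/(d+1)$, so
$v(\Delta)\ge M(D-1)/(2d+2)$. This forces $\Delta=0$ as soon as
$(D-1)/(2d+2)>2d\log_2D$.
\qed

\begin{prop}\label{prop:nolinks}
There is an absolute constant $C$ such that the following hold whenever
$k\ge Cg$.
\begin{enumerate}
\item No two distinct elements of $\Omega$ are linked at every place.
\item If $n=2$, then no four distinct elements of $\Omega$ satisfy
$\sum s(c_i)=0$ in $E$ at every place.
\end{enumerate}
\end{prop}

\pf (1) Suppose that $c_1,c_2$ are linked at every place. By Lemmas
\ref{lemma:congruence} and \ref{lemma:det}, there are plane curves $H_i$
of degree less than $D$, indexed by $i$ modulo $g$, such that $p_j\in H_j$
for all $j$. Assume $k/g>2D^3+D$. Then some irreducible component $Z$ of
$H_1$ contains more than $2D^2$ of the points $p_j$ with $j\equiv1\pmod g$
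and $1\le j\le k-gD$.

We claim that $\Psi^{\circ l}(Z)$ is a component of $H_{l+1}$ for
$0\le l\le gD$. If this holds for some $l<gD$, then
$\Psi^{\circ(l+1)}(Z)$ is an irreducible curve of degree less than $2D$.
It meets $H_{l+2}$ in more than $2D^2$ distinct points $p_{j+l+1}$, so by
B\'ezout's theorem it is a component of $H_{l+2}$. This proves the claim.

Since $H_1$ has fewer than $D$ components, two of the curves
$\Psi^{\circ gl}(Z)$, $0\le l\le D$, coincide. This gives a periodic curve
which contains two of $p_1,\dots,p_k$. Neither coordinate is constant on
it, contradicting Theorem \ref{thm:periodic}.

(2) Here $g=1$. The same lemmas put the whole orbit $(p_j)$ on one
hypersurface $R=0$ in $\C^4$, of degree less than $D$. Regard the $c_i$
and the coefficients of $R$ as indeterminates. The ideals
$(R,R\circ\Psi,\dots,R\circ\Psi^{\circ l})$ form an ascending chain in a
fixed polynomial ring, so they stabilize at an absolute index. Hence the
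forward invariant variety
\[ H=\{R\circ\Psi^{\circ l}=0\mbox{ for all }l\ge0\} \]
is cut out by boundedly many equations of bounded degree. It has at most
$B_0$ irreducible components, with $B_0$ absolute.

Assume $k>2B_0$. Some component $Z_0$ contains two of
$p_1,\dots,p_{B_0+1}$. Choose components $Z_l$ with
$\Psi(Z_l)\subset Z_{l+1}$. Then $Z_l=Z_{l'}$ for some $l<l'\le B_0$, and
$Z_l$ is periodic because $\Psi$ is finite. It contains two of
$p_1,\dots,p_k$, which again contradicts Theorem \ref{thm:periodic}.
\qed

\section{Galois groups}

We now assume the hypotheses of Theorem \ref{thm:main}, taking $C\ge6$ as
in Proposition \ref{prop:nolinks}. In all cases $k\ge6g$, and so
$q>6\ell$.

\begin{thm}\label{thm:double}
The group $G$ is doubly transitive on $\Omega$.
\end{thm}

\pf An orbit of $G$ is a union of clusters at every place, so $G$ is
transitive by Theorem \ref{thm:clusters}. Let $R$ be an orbit of $G$ on
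ordered pairs of distinct points, and put $R(c)=\{c'\;|\;(c,c')\in R\}$.
These sets have a common size $\rho$, and every point belongs to exactly
$\rho$ of them. Let $\delta(c_1,c_2)$ be the size of the symmetric
difference of $R(c_1)$ and $R(c_2)$.

Fix a place. The set $R(c)$ is invariant under the stabilizer of $c$ in
$I$. By Corollary \ref{cor:linked}, it differs in at most $\ell$ points
from a unique union of clusters $R^*(c)$. The clusters are the orbits of
$I$, so $R^*(c)$ depends only on the cluster of $c$. We have
$\delta(c_1,c_2)\le2\ell$ if $R^*(c_1)=R^*(c_2)$, and
$\delta(c_1,c_2)\ge q-2\ell>2\ell$ otherwise.

Thus $\delta\le2\ell$ is an equivalence relation. It is defined without
reference to a place, and its classes are unions of clusters at every
place. By Theorem \ref{thm:clusters} there is only one class. The mean of
$\delta$ over $\Omega\times\Omega$ is $2\rho(N-\rho)/N$. It follows that
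$\rho\le2\ell$ or $\rho\ge N-2\ell$.

In the first case $\rho<q-1$, so by Corollary \ref{cor:linked} each pair
in $R$ is linked at every place. This is impossible if $g=1$, since then
$\ell=1$. In general it is excluded by Proposition \ref{prop:nolinks}. So
every orbit $R$ has $\rho>N/2$, and there is only one.
\qed

We quote the classification of doubly transitive groups
\cite[Thm.~5.3]{Cam}, which rests on that of finite simple groups.

\begin{thm}\label{thm:cfsg}
Let $G$ be doubly transitive of degree $N>276$, not containing $A_N$. Then
one of the following holds, where $Q$ is a prime power.
\begin{enumerate}
\item $G$ has a regular elementary abelian normal subgroup.
\item The socle of $G$ is $\mathrm{PSL}_d(Q)$, and $N=(Q^d-1)/(Q-1)$.
\item The socle is $\mathrm{PSU}_3(Q)$ or ${}^2G_2(Q)$ with $N=Q^3+1$, or
it is $\mathrm{Sz}(Q)$ with $N=Q^2+1$.
\item $G=\mathrm{Sp}_{2d}(2)$, acting on the $N=2^{d-1}(2^d\pm1)$
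quadratic forms of one type which polarize to the symplectic form.
\end{enumerate}
\end{thm}

\noindent{\bf Proof of Theorem \ref{thm:main}.} We have $N=rq>276$. We
exclude the four cases in turn, using the subgroup
$V\rtimes\F_q^\times$ and the element $\tau$ of Proposition
\ref{prop:inertia}.

\head{The affine case.} Here $N$ is a prime power. For $n\ge3$ we have
$2r\equiv\sum_{d|n}\mu(n/d)(-1)^d=0\pmod3$, so $N$ is divisible by $6$.
Hence $n=2$, $r=1$ and $N=q$.

Let $V_1$ be the regular normal subgroup, and fix a place. Both $V$ and
$V_1$ are $2$-groups, so the centralizer of $V$ in $V_1$ is nontrivial. It
is normalized by $\tau$. Now $\tau$ fixes one point and permutes the
others cyclically, so it acts transitively on $V_1-\{1\}$ by conjugation.
Therefore $V$ centralizes $V_1$, which implies $V=V_1$.

This holds at every place. Let $\{c_1,\dots,c_4\}$ be an orbit of a
subgroup of $V_1$ of order four. Since $V$ acts on the cluster by
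translating $s$, we have $\sum s(c_i)=0$ at every place. This contradicts
Proposition \ref{prop:nolinks}.

\head{The projective cases.} In cases 2 and 3, $Q$ is odd because $N$ is
even. This excludes the Suzuki groups. The others embed in
$\mathrm{P\Gamma L}_d$ over a finite field of odd characteristic, with
$d=3$ for the unitary groups and $d=7$ for the Ree groups. As $V$ is the
commutator subgroup of $V\rtimes\F_q^\times$, it lies in
$\mathrm{PGL}_d$.

An elementary abelian $2$-subgroup of $\mathrm{PGL}_d$ in odd
characteristic has rank at most $d$. Indeed, commutators of lifts define
an alternating form on it, of rank $2a$, say. Over the algebraic closure,
the lifts of the radical have at most $d/2^a$ common eigenspaces, since
each has dimension divisible by $2^a$. So the rank is at most
$2a+d/2^a-1\le d$.

The rank of $V$ is $k(n/g-1)$. This is at least $k$, and also at least
$kn/2g\ge3n$. So $d\ge13$, which excludes case 3. Also $d\ge3L/4$, so in
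case 2 we get $N\ge3^{3L/4-1}>2^{L-1}$, a contradiction.

\head{The symplectic case.} The element $\tau$ has odd order. So the
natural module is the orthogonal sum of the fixed space of $\tau$ and a
complement, of dimension $2e$, say. The difference of two fixed quadratic
forms is the square of a fixed linear form, so $\tau$ has at most
$2^{2d-2e}$ fixed points. It has exactly $N/q>2^{2d-2-k}$, whence
$2e\le k+1$. An element of odd order in $\mathrm{Sp}_{2e}(2)$ lies in a
maximal torus, of order $\prod(2^{e_i}\pm1)$ with $\sum e_i=e$. Thus
$2^k-1\le3^e\le3^{(k+1)/2}$, which is false for $k\ge13$.
\qed

\section{Hubbard trees}

Every quadratic polynomial is conjugate to exactly one $f_c$. By the
classification of Douady and Hubbard \cite{DH} and Poirier \cite{Poi},
isomorphism classes of quadratic Hubbard trees are therefore in bijection
with postcritically finite parameters $c$. The action of $\Gamma$ on trees
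defined in \cite{Pil} corresponds to its action on parameters. Call a type
{\em admissible} if it satisfies the three conditions of Theorem
\ref{thm:main}.

\begin{thm}\label{thm:trees}
\begin{enumerate}
\item For every $\epsilon>0$, all but a proportion $O(L^{-1+\epsilon})$ of
the quadratic Hubbard trees with $L$ postcritical points have admissible
type.
\item For each admissible type, choose an even permutation of the Hubbard
trees of that type. Then a single element of $\Gamma$ induces all of these
permutations.
\end{enumerate}
\end{thm}

\pf (1) There are $L$ types $(k,n)$ with $k+n=L$. Each has at most
$2^{L-1}$ parameters, and each admissible one has $rq\ge2^{L-2}$. Let
$t=O(L^\epsilon)$ be the number of divisors of $L$. The condition $n|k$
means $n|L$, and so holds for $t$ types. Since $\gcd(k,n)$ divides $L$,
the inequality $k<C\gcd(k,n)$ holds for $O(t)$ types. Finally,
$2^k<400L$ holds for $O(\log L)$ types.

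(2) The closed commutator subgroup $\Gamma'$ of $\Gamma$ maps onto each of
the alternating groups in question. These are nonabelian simple groups. By
Goursat's lemma and compactness, $\Gamma'$ maps onto their product
provided that the kernels are distinct.

Suppose that two admissible types $(k,n)$ and $(k',n')$ give the same
kernel $K$. Then their sets of parameters have the same size $N$. Since
$\mathrm{Aut}(A_N)=S_N$, both actions of $\Gamma$ are recovered from its
action by conjugation on $\Gamma'/K$. So $\Omega_{k,n}$ and
$\Omega_{k',n'}$ are isomorphic $\Gamma$-sets. The orbits of an inertia
group at $2$ have sizes $2^k$ and $2^{k'}$ respectively, so $k=k'$. The
two values of $r$ then agree, and $2^{n-2}\le r<2^{n-1}$ gives $n=n'$.
\qed

\begin{cor}
Let $c$ have admissible type. Then $\Q(c)$ has no subfields other than
$\Q$ and itself, and $c$ cannot be expressed by radicals. Two tuples of
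distinct Hubbard trees of admissible types, each omitting at least two
trees of every type, are Galois conjugate if and only if corresponding
entries have the same type.
\end{cor}

\noindent{\bf Remark:} Pink \cite{Pin} showed that the tower of monodromy
groups of the iterates of a postcritically finite quadratic polynomial
depends only on its type. So the invariants proposed in \cite{Pil} cannot
distinguish two trees of the same type. For admissible types, Theorem
\ref{thm:trees} shows that no other Galois invariant can do so either.

\medskip

When $n$ divides $k$, the constant term $2\alpha$ in the proof of
Proposition \ref{prop:cluster} vanishes. Inertia then acts through a
cyclic group, and the argument for Theorem \ref{thm:double} breaks down.

\head{Question:} {\em Is $G_{k,n}$ the full symmetric group for every type
$(k,n)$, including $k=0$?}

\begin{thebibliography}{GNY}

\bibitem[BG]{BG} R. Benedetto and V. Goksel, Misiurewicz polynomials and
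dynamical units, Part I, arXiv:2201.07868.

\bibitem[BP]{BP} E. Bombieri and J. Pila, The number of integral points on
arcs and ovals, {\em Duke Math. J.} 59 (1989).

\bibitem[Bou]{Bou} T. Bousch, {\em Sur quelques probl\`emes de dynamique
holomorphe}, thesis, Universit\'e de Paris-Sud, Orsay, 1992.

\bibitem[BEK]{BEK} X. Buff, A. Epstein and S. Koch, Rational maps with a
preperiodic critical point, arXiv:1806.11221.

\bibitem[Cam]{Cam} P. Cameron, Finite permutation groups and finite simple
groups, {\em Bull. London Math. Soc.} 13 (1981).

\bibitem[Dob]{Dob} E. Dobrowolski, On a question of Lehmer and the number
of irreducible factors of a polynomial, {\em Acta Arith.} 34 (1979).

\bibitem[DH]{DH} A. Douady and J. Hubbard, {\em \'Etude dynamique des
polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.

\bibitem[GNY]{GNY} D. Ghioca, K. Nguyen and H. Ye, The dynamical
Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split
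rational maps, {\em J. Eur. Math. Soc.} 21 (2019).

\bibitem[Gok]{Gok} V. Goksel, On the orbit of a post-critically finite
polynomial of the form $x^d+c$, arXiv:1806.01208.

\bibitem[HS]{HS} P. Habegger and H. Schmidt, Lower bounds for the
canonical height of a unicritical polynomial and capacity, {\em Forum
Math. Sigma} 12 (2024).

\bibitem[HB]{HB} D. R. Heath-Brown, The density of rational points on
curves and surfaces, {\em Ann. of Math.} 155 (2002).

\bibitem[IM]{IM} P. Ingram and J. Mello, Post-critically finite
polynomials over cyclotomic closures of number fields, arXiv:2610.15257.

\bibitem[LS]{LS} E. Lau and D. Schleicher, Internal addresses in the
Mandelbrot set and irreducibility of polynomials, Stony Brook IMS Preprint
1994/19.

\bibitem[MS]{MS} A. Medvedev and T. Scanlon, Invariant varieties for
polynomial dynamical systems, {\em Ann. of Math.} 179 (2014).

\bibitem[Mil]{Mil} J. Milnor, Arithmetic of unicritical polynomial maps,
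in {\em Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014.

\bibitem[Pil]{Pil} K. Pilgrim, Dessins d'enfants and Hubbard trees,
arXiv:math/9905170.

\bibitem[Pin]{Pin} R. Pink, Profinite iterated monodromy groups arising
from quadratic polynomials, arXiv:1307.5678.

\bibitem[Poi]{Poi} A. Poirier, On postcritically finite polynomials,
part 2: Hubbard trees, arXiv:math/9307235.

\bibitem[San]{San} K. Sano, Postcritically finite unicritical polynomials
over CM fields, arXiv:2611.16354.

\bibitem[Zha]{Zha} G.-R. Zhang, A Bogomolov property for moduli spaces of
polynomials over abelian extensions, arXiv:2610.06382.

\end{thebibliography}

\end{document}
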